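\documentclass[11pt,leqno]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\theoremstyle{plain}
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{cor}[subsubsection]{Corollary}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{alem}{Lemma}[section]
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}\newcommand{\F}{\mathbb F}\newcommand{\Gm}{\mathbb G_{\mathrm m}}
\newcommand{\Qb}{\overline{\mathbb Q}}\newcommand{\one}{\mathbf 1}
\newcommand{\bK}{\mathbf K}\newcommand{\bD}{\mathbf D}\newcommand{\Dst}{\mathbf D_{\mathrm{st}}}
\newcommand{\sS}{\mathscr S}\newcommand{\sC}{\mathscr C}\newcommand{\sF}{\mathscr F}
\newcommand{\cA}{\mathcal A}\newcommand{\cV}{\mathcal V}\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}\newcommand{\cG}{\mathcal G}\newcommand{\cO}{\mathcal O}
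\newcommand{\DM}{\mathrm{DM}}\newcommand{\WD}{\mathrm{WD}}\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\Log}{\mathrm{Log}}\newcommand{\Fr}{\mathrm{Fr}}\newcommand{\Fix}{\mathrm{Fix}}
\newcommand{\HK}{\mathrm{HK}}\newcommand{\MW}{\mathrm{MW}}\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\cris}{\mathrm{cris}}\newcommand{\der}{\mathrm{der}}\newcommand{\ad}{\mathrm{ad}}
\newcommand{\ab}{\mathrm{ab}}\newcommand{\an}{\mathrm{an}}\newcommand{\pr}{\mathrm{pr}}
\newcommand{\iHom}{\underline{\mathrm{Hom}}}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Res}{Res}\DeclareMathOperator{\Ind}{Ind}

\begin{document}
\title{Lefschetz number formula for Shimura varieties of abelian type:\\ the case $\ell=p$, and independence of $\ell$ at every level}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

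\begin{abstract}
Consider a Shimura variety of abelian type with an automorphic $\lambda$-adic sheaf. We prove that the Lefschetz number, on compactly supported cohomology, of a Hecke operator times an element of a Weil group at $p$ is independent of $\lambda$, including $\lambda\mid p$. There is no condition on $p$, on the ramification of the group, or on the level and the Hecke operator at $p$. At hyperspecial level the $p$-adic cohomology is crystalline, and Kottwitz's formula holds for the crystalline Frobenius. This removes the hypothesis $\ell\ne p$ from the theorems of Lee and of Kisin, Shin and Zhu.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Statement of the main results}

Kottwitz \cite{Ko} conjectured a formula for the Lefschetz number of a Frobenius-twisted Hecke operator on the $\ell$-adic cohomology of a Shimura variety with hyperspecial level at $p\neq\ell$. It was proved by D.~U.~Lee \cite{Lee} for Hodge type, and by Kisin, Shin and Zhu \cite{KSZ} for abelian type. We prove it for $\ell=p$, as a consequence of an independence theorem that needs no hypothesis at $p$.

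Let $(G,X)$ be a Shimura datum of abelian type with reflex field $E$, and $\bK\subset G(\A_f)$ a neat compact open subgroup. Let $\xi$ be an algebraic representation of $G$ over a number field $L$. As in \cite{KSZ}, we assume that $\xi$ is trivial on the anticuspidal part of the center. This makes the sheaves below exist, and is automatic when the center has equal ranks over $\Q$ and $\mathbb R$. Each finite place $\lambda$ of $L$ gives a lisse sheaf $\sF_{\xi,\lambda}$, and we put
\[H^i_\lambda=H^i_c(\Sh_{\bK}(G,X)_{\Qb},\sF_{\xi,\lambda}).\]
Hecke algebras have coefficients in $L$. Fix a prime $\wp\mid p$ of $E$, with residue field of order $q=p^r$.

Suppose first that $\bK=\bK_p\bK^p$ with $\bK_p$ hyperspecial. For $\lambda\nmid p$, let $D^i_\lambda=H^i_\lambda$ and let $\Phi_\wp$ be a geometric Frobenius. For $\lambda\mid p$, let $D^i_\lambda$ be the free $E_\wp\otimes_{\Q_p}L_\lambda$-module $D_{\cris,E_\wp}(H^i_\lambda)$ and let $\Phi_\wp=\varphi^r$.

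\begin{thm}\label{thm:A}
Assume that $\bK_p$ is hyperspecial.

(1) For $\lambda\mid p$, every $H^i_\lambda$ is crystalline at $\wp$.

(2) Let $f^p\in\mathcal H(G(\A_f^p)/\!\!/\bK^p)$. There is $m(f^p)$ such that, for all $m\ge m(f^p)$ and \emph{every} finite place $\lambda$ of $L$,
\begin{multline}\label{eq:K}
\sum_i(-1)^i\tr(\Phi_\wp^m\times f^p\mid D^i_\lambda)\\
=\sum_{\gamma_0}\ \sum_{\mathfrak c,\ \alpha(\mathfrak c)=0}
\frac{c_1(\mathfrak c)\,c_2(\gamma_0)}{|\pi_0(G_{\gamma_0})(\Q)|}\,
\mathrm O_{\mathfrak c}(f^p)\,\mathrm{TO}_{\mathfrak c}(\phi_{mr})\,\tr\xi(\gamma_0).
\end{multline}
Moreover, the set of $m\geq1$ for which \eqref{eq:K} holds does not depend on $\lambda$.
\end{thm}

The right side is that of \cite[Theorem 2]{KSZ}: a sum over $\mathbb R$-elliptic classes $\gamma_0$ and over Kottwitz parameters $\mathfrak c$ of level $q^m$ with trivial invariant. In the setting of \cite{Lee} one may use instead the sum over stable Kottwitz triples given there. In that setting one may therefore take $m(f^p)=1$, for every $\lambda$, if $G^{\ad}$ is anisotropic or $f^p$ is the identity.

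Now let $p$ and $\bK$ be arbitrary. The representation $H^i_\lambda$ has an associated Weil--Deligne representation $\WD(H^i_\lambda)$ at $\wp$. For $\lambda\mid p$ this is Fontaine's construction, which applies because $H^i_\lambda$ is potentially semistable (see Lemma \ref{lem:red}).

\begin{thm}\label{thm:B}
For every $f\in\mathcal H(G(\A_f)/\!\!/\bK)$ and every $w$ in the Weil group $W_{E_\wp}$, there is a number $\mathrm{Lef}(w,f)\in L$ such that
\[\sum_i(-1)^i\tr\bigl(w\times f\mid \WD(H^i_\lambda)\bigr)=\mathrm{Lef}(w,f)\]
for every finite place $\lambda$ of $L$, including those above $p$.
\end{thm}

Here $G_{\Q_p}$ may be ramified or not quasi-split, $p$ may be $2$, $f$ may be nontrivial at $p$, and $w$ may lie in inertia. We use the known case $\lambda\nmid p$ of \eqref{eq:K} to deduce Theorem \ref{thm:A}(2). It plays no part in the proof of Theorem \ref{thm:B}.

\subsection{Strategy and ideas of proof}

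Independence of $\ell$ is usually proved by writing a trace as an intersection number. For general Hodge type, however, $\sF_{\xi,\lambda}$ is cut out of the cohomology of an abelian scheme by Hodge classes that are not known to be algebraic. At deep level there is a second difficulty: the integral models are singular, and the Hecke correspondences at $p$ need not be quasi-finite on them.

We treat the base and the coefficients separately. Theorem \ref{thm:fix} writes the Lefschetz number, after a large Frobenius twist, as a finite sum $\sum_j a_jt_j$. The rational numbers $a_j$ come from a zero-cycle attached to the motivic nearby cycles of the base, so they involve neither $\lambda$ nor the sheaf. The $t_j$ are traces on the cohomology of individual abelian varieties over $\overline\F_p$. The operator on the coefficients can be any morphism of lisse sheaves, so no algebraicity is needed.

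Three further steps give the application to Shimura varieties. The boundary contributes nothing (Proposition \ref{prop:clean}). Each $t_j$ is the trace of a quasi-isogeny, which lifts to characteristic zero once the Shimura datum is enlarged (Proposition \ref{prop:conj}). Finally, Hecke correspondences of abelian type become $\Qb$-linear quasi-isogenies on a cover of Hodge type (Lemma \ref{lem:red}).

\subsection{Further results: individual degrees}

\begin{cor}\label{cor:C}
Suppose that $f$ annihilates the kernel of $H^*_c\to H^*$, as it does whenever $\Sh_{\bK}$ is proper. Suppose also that either $\bK=\bK_p\bK^p$ with $\bK_p$ hyperspecial, or $\xi$ is absolutely irreducible with regular highest weight. Then for each $i$ and each $w\in W_{E_\wp}$, the trace of $w\times f$ on $\WD(H^i_\lambda)$ lies in $L$ and is independent of $\lambda$.
\end{cor}

We do not separate the degrees in general, and we do not compare monodromy operators. Shimura data that are not of abelian type are outside the reach of the method.

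\subsection{Comments on earlier works}

For constant coefficients, independence of $\ell$ goes back to Katz and Messing \cite{KM} and, over local fields, to Ochiai \cite{Oc}. Algebraic correspondences were treated by Saito \cite{Sa1} and Mieda \cite{Mi1,Mi2}. Saito \cite{Sa2} compared $\ell$-adic and $p$-adic traces on Shimura curves with coefficients. Zheng \cite{Zh} showed that the six operations preserve compatible systems for $\ell\ne p$. Theorem \ref{thm:A}(1) extends a result of Lovering \cite{Lo} for proper Shimura varieties. Kisin and Zhou \cite{KZ} proved independence of $\ell$, including $\ell=p$, for the Mumford--Tate valued representation of a single semistable abelian variety.

Several of our tools adapt existing ones. Theorem \ref{thm:comp} restates work of Binda, Gallauer and Vezzani \cite{BGV}. Proposition \ref{prop:FV} is a form of the theorem of Fujiwara \cite{Fu} and Varshavsky \cite{Va}, whose motivic version is due to Jin \cite{Ji}. We prove the form we need by a blow-up, in the spirit of \cite{KS}. Proposition \ref{prop:clean} is a motivic version of a theorem of Lan and Stroh \cite{LS}. Proposition \ref{prop:conj} uses Kisin's method of lifting \cite{Ki2}, and restriction of scalars from a totally real field as in \cite{KMS,KZ}. It is closely related to Milne's rationality conjecture, the subject of the recent preprint \cite{OAI}, which we do not use.

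Section 2 proves the fixed point formula, and Section 3 applies it. Appendix A contains a vanishing lemma.

\medskip\noindent\textbf{Notations.}
We take $\Qb\subset\C$ and fix an embedding $\Qb\to\Qb_p$ inducing $\wp$. Embeddings of coefficients are denoted $\iota:\Qb\to\Qb_\ell$. The completed maximal unramified extension of $\Q_p$ is $\breve\Q_p$. The map $n:W_{\Q_p}\to\Z$ sends a geometric Frobenius to $1$, and its kernel is $I$. For $\ell=p$, an element $w$ acts on $\WD$ through the operator $w\varphi^{n(w)}$ on $D_{\mathrm{pst}}$. Schemes are separated and of finite type over $\Z_p$. The generic fiber of $\sS$ is $S$, and a subscript $0$ denotes restriction to the special fiber. Traces on complexes are alternating sums.

\section{Motivic preparations}

\subsection{Motives and their realizations in characteristic $p$}

Let $\DM(S)$ be the category of \'etale motives with rational coefficients, with unit $\one$. We use the six operations, their preservation of constructible objects, absolute purity and $h$-descent \cite{CD}. For $\pi:S\to\Spec\F_p$, put $\omega_S=\pi^!\one$ and $DF=\iHom(F,\omega_S)$. Then $\Hom(\one,\omega_S)=\mathrm{CH}_0(S)_\Q$. For constructible $F$ there is a K\"unneth isomorphism $DF\boxtimes F\cong\iHom(\pr_1^*F,\pr_2^!F)$ \cite{Ci,JY}.

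The absolute Frobenius $\Fr$ comes with a natural monoidal isomorphism $\Fr^*F\cong F$, compatible with pullback. Over $\Spec\F_p$ this is an automorphism $\Phi$ of the identity functor. It acts on $\one(-1)$ by $p$, and on $\pi_!F$ through the correspondence $(\Fr,\mathrm{id})$.

For each prime $\ell$ let $R_\ell:\DM(\F_p)\to D(\Q_\ell)$ be the realization given by geometric $\ell$-adic cohomology if $\ell\ne p$, and by rigid cohomology if $\ell=p$. It is monoidal and preserves colimits. It takes $\Phi$ to the geometric Frobenius, respectively to $\varphi$. Its right adjoint takes $\Q_\ell$ to a commutative algebra $\mathbb E_\ell$. Let $D_\ell(S)$ be the category of $\mathbb E_\ell$-modules in $\DM(S)$; thus $D_\ell(\F_p)=D(\Q_\ell)$.

These categories have six operations, and tensoring with $\mathbb E_\ell$ commutes with them on constructible objects \cite[\S17.2]{CD}. (The reason is that $\mathbb E_\ell$ is a filtered colimit of dualizable objects.) We denote a motive and its image in $D_\ell(S)$ by the same symbol. In $D_\ell$ we have
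\begin{equation}\label{eq:neg}
H^i(S,\one(j))=0\qquad(i<0).
\end{equation}
This is clear for smooth $S$, and follows in general from $h$-descent and alterations.

\subsection{Nearby cycles and Weil--Deligne representations}

For a $\Z_p$-scheme $\sS$, with inclusions $j:S\to\sS$ and $i:\sS_0\to\sS$, put $\chi=i^*j_*$. This functor is lax monoidal, preserves constructibility, and commutes with proper pushforward and smooth pullback. If $\cV\in\DM(\sS)$ is dualizable, then $\chi(M\otimes\cV)=\chi(M)\otimes\cV_0$. For every morphism $g$ there are natural maps
\[g^*\chi\to\chi g^*,\qquad \chi g^!\to g^!\chi,\qquad \chi g_*\to g_*\chi,\qquad g_!\chi\to\chi g_!.\]

Let $\Log\in\DM(\Q_p)$ be the colimit of the symmetric powers of the Kummer extension of $\one(-1)$ by $\one$ with class $p$. There is a triangle
\begin{equation}\label{eq:log}
\one\to\Log\to\Log(-1).
\end{equation}
Over the integers of any finite extension of $\Q_p$, we have $\chi\one=\one\oplus\one(-1)[-1]$. Since $p$ has nonzero valuation, $\one\to\chi\Log$ is an isomorphism (cf.\ \cite[\S11]{Ay}).

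Let $V$ be an $\ell$-adic representation of $\Gal(\Qb_p/\Q_p)$, potentially semistable if $\ell=p$, or a filtered colimit of such. Put $\bD(V)=V^I$ if $\ell\ne p$, and $\bD(V)=D_\cris(V)$ if $\ell=p$. In both cases $\bD(V)=\WD(V)^{I,N=0}$, with a Frobenius $\Phi$. The Weil--Deligne representation of $\Log$ is $\Q_\ell[x]$, with $N=d/dx$ and $\Phi x=px$. Hence
\[\Dst(V):=\bD(V\otimes\Log)\cong\WD(V)^I.\]
Write $H^i_\ell(M)$ for the \'etale realization of $M\in\DM(\Q_p)$.

\begin{thm}\label{thm:comp}
For every $\ell$ there are natural maps $\alpha_M:H^iR_\ell(\chi M)\to\bD(H^i_\ell M)$, compatible with $\Phi$ and with products, such that:

(a) $\alpha_{M\otimes\Log}$ is bijective for all $M$;

(b) if $M$ is the cohomological motive of an abelian variety $A$ with good reduction over a finite extension of $\Q_p$, then the composite $H^i(A_0)\to H^iR_\ell(\chi M)\to\bD(H^i_\ell M)$ is the specialization isomorphism, respectively the crystalline comparison isomorphism.
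\end{thm}

\begin{proof}
For $\ell\neq p$, the realization commutes with the six operations \cite{Ay}. So $R_\ell(\chi M)$ is the cohomology of $I$, and we let $\alpha_M$ be the edge map. Part (a) holds because $V\otimes\Log$ has no higher $I$-cohomology, and (b) is clear.

For $\ell=p$ we use the category $\mathrm{RigDA}(K)$ of rigid analytic motives over a finite extension $K$ of $\Q_p$, with residue field $k$ and maximal unramified subfield $K_0$. The following facts are known, and are functorial in $K$.
\begin{itemize}
\item[(H1)] There is a monoidal colimit-preserving functor $\MW:\DM(k)\to\mathrm{RigDA}(K)$ whose right adjoint $\chi^\an$ satisfies $\chi^\an(M^\an)=\chi M$. After a finite extension of $K$, any compact object lies in the localizing subcategory generated by the image of $\MW$ \cite[\S\S3.7--3.8]{AGV}.
\item[(H2)] Overconvergent Hyodo--Kato cohomology, normalized covariantly, defines a lax monoidal colimit-preserving functor $\HK$ from $\mathrm{RigDA}(K)$ to complexes of $(\varphi,N)$-modules over $K_0$. It satisfies finite Galois descent, and $\HK\circ\MW$ is rigid cohomology with $N=0$ \cite{CN}, \cite[\S3]{BKV}, \cite[\S4]{BGV}.
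\item[(H3)] For $M\in\DM(K)$ there is a natural multiplicative isomorphism $H^i\HK(M^\an)\cong D_{\mathrm{st},K}(H^i_pM)$. This combines the semistable comparison theorem \cite{Be,DN} with the agreement of algebraic and analytic Hyodo--Kato cohomology \cite{CN,Sh}. For good reduction it is the usual crystalline comparison \cite{Ni}.
\end{itemize}
Define $\alpha_M$ by applying $\HK$ to the counit $\MW(\chi M)\to M^\an$. It lands in the kernel of $N$, has the stated compatibilities, and satisfies (b).

For (a) we may assume that $M$ is constructible. By Galois descent we may extend $K$ as in (H1). Both $H^iR_p\chi^\an(-\otimes\Log)$ and $H^i\HK(-\otimes\Log)^{N=0}\cong H^i\HK(-)$ are cohomological functors that commute with sums. So it suffices to treat objects $\MW(M')$, and by the projection formula to treat $\one$. There both sides are $K_0$, in degree $0$.
\end{proof}

\subsection{Deligne's conjecture for motivic sheaves}

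Let $b=(b_1,b_2):C\to S\times S$ be a correspondence of $\F_p$-schemes, with fixed scheme $\Fix$. Let $F$ be a constructible motive on $S$. We have $\iHom(b_1^*F,b_2^!F)=b^!(DF\boxtimes F)$. Base change to the diagonal and evaluation give
\[\mathrm{Tr}_F:\iHom(b_1^*F,b_2^!F)|_{\Fix}\to\omega_{\Fix}.\]
If $b_1$ is proper, a morphism $U:b_1^*F\to b_2^!F$ in $D_\ell(C)$ induces an endomorphism $U_*$ of $R_\ell(\pi_!F)$.

\begin{prop}\label{prop:FV}
Let $c_1,c_2:C\to S$ be proper. There is $n_0$ such that, for $n\ge n_0$ and $b=(\Fr^nc_1,c_2)$, the scheme $\Fix$ is proper and
\[\tr(U_*)=\int_{\Fix}\mathrm{Tr}_F(U)\]
for all $\ell$, $F$ and $U$.
\end{prop}

\begin{proof}
Choose a compactification $j:S\to\bar S$ whose boundary is the support of an effective Cartier divisor $Z$. Let $t$ be the canonical section of $\cO(Z)$. Choose a compactification $\bar C\to\bar S\times\bar S$ in which $C$ is dense. Since the $c_i$ are proper, both inverse images of $Z$ have support $\bar C\setminus C$. Put $t_i=\pr_i^*t$. For large $n$, it follows that $t_2^3$ divides $t_1$ locally on $\bar C$, after pullback by $b$.

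Let $\rho:P\to\bar S\times\bar S$ be the closed subscheme $\{st_1=t_2^2\}$ in the total space of $\cO(-Z)\boxtimes\cO(2Z)$, where $s$ is the tautological section. The map $\rho$ is an isomorphism over $O=S\times\bar S$. Let $a:O\to P$ be the resulting open immersion. The diagonal $\Delta$ lifts to $\delta:\bar S\to P$ by $s=t$, and $\delta(Z)\subset\{s=0\}$.

The map $C\to P$ is proper. Indeed, write locally $t_1=ht_2^3$ on $\bar C$. On the proper $P$-scheme $\bar C\times_{\bar S\times\bar S}P$ we have $t_2^2(1-sht_2)=0$. So the open subset $C=\{t_2\ne0\}$ is also closed. In particular $\Fix=C\times_P\bar S$ is proper.

Put $\cK=D(j_!F)\boxtimes j_!F$. It is the direct image of its restriction $\cK_O$ to $O$. The pushforward of $U$ is a class
\[[U]\in H^0(O,\cK_O)=H^0(\bar S\times\bar S,\cK)=\End R_\ell(\pi_!F),\]
which equals $U_*$. By duality and the K\"unneth formula, $\tr(U_*)=\int_{\bar S}\mathrm{ev}\,\Delta^*[U]$.

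Since $C\to P$ is proper with image in $O$, we can also push $U$ forward to a class $[U]'\in H^0(P,a_!\cK_O)$. The classes $[U]'$ and $\rho^*[U]$ have the same image under
\[a_!\cK_O\to a_*\cK_O\leftarrow\rho^*\cK.\]
Both arrows become isomorphisms after applying $\delta^*$. This is clear over $S$. Over $Z$ all three objects vanish, the middle one by Lemma \ref{lem:A}. Thus $\Delta^*[U]=\delta^*[U]'$. By base change, $\mathrm{ev}\,\delta^*[U]'$ is the pushforward of $\mathrm{Tr}_F(U)$ from $\Fix$.
\end{proof}

\subsection{A fixed point formula for families of abelian varieties}

Let $\pi:\sS\to\Spec\Z_p$ have smooth generic fiber of pure dimension $d$, and let $g:\cA\to\sS$ be an abelian scheme. Call $\cA$ \emph{clean} if
\[(\pi g)_!\chi\one\to\chi(\pi g)_!\one\]
is an isomorphism. Fix $e\ge0$, and let $V_\ell=R^eg_*\Qb_\ell$ on $S$.

Let $c_1,c_2:\sC\to\sS$ be proper, where $\sC$ is flat over $\Z_p$ and $C$ is smooth of pure dimension $d$. Any morphism $u:c_1^*V_\ell\to c_2^*V_\ell$ of sheaves on $C$ defines a Galois-equivariant operator $T_u=c_{2*}\circ u\circ c_1^*$ on $H^i_c(S_{\Qb_p},V_\ell)$.

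Say that $z\in\sC(\overline\Z_p)$ is \emph{$n$-fixed} if the reductions $x_i$ of the points $c_i(z)$ satisfy $x_2=\Fr^nx_1$. There is then a Frobenius isogeny $\mathsf F:\cA_{x_1}\to\cA_{x_2}$. Let $H^e(\cA_{x_i})$ denote $\ell$-adic cohomology, or crystalline cohomology if $\ell=p$, with scalars extended to $\Qb_\ell$. By specialization or crystalline comparison, $u$ gives a map $u_z:H^e(\cA_{x_1})\to H^e(\cA_{x_2})$. Put
\[t_z(u)=\tr\bigl(u_z\circ\mathsf F^*\mid H^e(\cA_{x_2})\bigr).\]

\begin{thm}\label{thm:fix}
For each sufficiently large $n$ there are finitely many $n$-fixed points $z_j$ and numbers $a_j\in\Q$, depending only on $(c_1,c_2)$ and $n$, such that
\[\sum_i(-1)^i\tr\bigl(T_u\Phi^n\mid\Dst H^i_c(S_{\Qb_p},V_\ell)\bigr)=\sum_ja_j\,t_{z_j}(u)\]
for every clean $\cA$, every prime $\ell$ and every $u$.
\end{thm}

\begin{proof}
By linearity we may use $\Q_\ell$-coefficients. Both sides are additive over the components of $C$, and an alteration of degree $m$ multiplies $T_u$ by $m$. By \cite[Theorem 6.5]{dJ}, we may thus assume that $\sC$ is regular and that its reduced special fiber is a strict normal crossings divisor $\bigcup_k D_k$.

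\textbf{Step 1: passage to $\chi$.}
Let $\cV$ be the direct summand of $g_*\one[e]$ on which multiplication by an integer $m$ acts by $m^e$ \cite{AHP}. It is dualizable and realizes to $V_\ell$. Put $\cE=c_1^*\cV^\vee\otimes c_2^*\cV$. In $\DM(\Q_p)$ put
\[M=\pi_!(\cV|_S),\qquad Q=(\pi c_1)_*(\cE|_C).\]
Purity gives $c_2^!\one=\one$ on $C$. Pullback, product and the Gysin map then define a pairing $Q\otimes M\to M$. The morphism $u$ is a Galois-invariant element of $H^0_\ell(Q)$, and acts through this pairing as $T_u$.

Consider the long exact sequence for $R_\ell\chi(Q\otimes-)$ attached to \eqref{eq:log}. By Theorem \ref{thm:comp}(a), the image of $u$ in $\bD(H^0_\ell Q\otimes\Log)$ defines an element of $H^0R_\ell\chi(Q\otimes\Log)$ that dies in the next term. Hence $u=\alpha_Q(\tilde u)$ for some $\tilde u\in H^0R_\ell(\chi Q)$.

Since $\chi$ is lax monoidal, $\tilde u$ defines an operator $\tilde T$ on the long exact sequence for $R_\ell\chi(M\otimes-)$ attached to \eqref{eq:log}. On the terms involving $\Log$, Theorem \ref{thm:comp} identifies $\tilde T$ with $T_u$. Therefore
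\begin{equation}\label{eq:step1}
\tr(\tilde T\Phi^n\mid R_\ell\chi M)=(1-p^n)\sum_i(-1)^i\tr(T_u\Phi^n\mid\Dst H^i_\ell M).
\end{equation}

\textbf{Step 2: localization.}
Let $\Psi=\chi\one$ on $\sS_0$ and $\Psi'=\chi\one$ on $\sC_0$. Cleanness gives $\chi M=\pi_!(\Psi\otimes\cV_0)$. There is a morphism of motives
\[\beta:\Psi'\otimes c_1^*\Psi\to\Psi'=\chi c_2^!\one\to c_2^!\Psi .\]
The image of $\tilde u$ under $\chi Q\to(\pi c_1)_*(\Psi'\otimes\cE_0)$ is a morphism $v:c_1^*\cV_0\to\Psi'\otimes c_2^*\cV_0$ in $D_\ell(\sC_0)$. Composing $v$ and $\beta$ gives
\[U:c_1^*(\Psi\otimes\cV_0)\to c_2^!(\Psi\otimes\cV_0).\]
We have $U_*=\tilde T$. Indeed, both are composites of a pullback, a product and a Gysin map. The transformation $\pi_!\chi\to\chi\pi_!$ commutes with the first and third because the $c_i$ are proper. For the product, choose a compactification $J$ of $\sC$. One must compare two maps whose source is of the form $\chi(J_*A)\otimes J_!\chi B$. This source is an extension by zero from $\sC_0$, and there the two maps agree.

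Let $U_n$ be the twist of $U$ by $\Fr^{n*}\cong\mathrm{id}$. By Proposition \ref{prop:FV}, for large $n$ the left side of \eqref{eq:step1} equals $\int_\Fix\mathrm{Tr}_{\Psi\otimes\cV_0}(U_n)$.

\textbf{Step 3: separating the base from the coefficients.}
Twisting $\beta$ by Frobenius and applying $\mathrm{Tr}_\Psi$ gives a morphism
\[\tau:\Psi'|_\Fix\to\omega_\Fix\quad\text{in }\DM(\Fix).\]
It is independent of $\cA$, $\ell$ and $u$. On $\Fix$, the Frobenius twist of $v$ is a morphism $c_2^*\cV_0\to\Psi'\otimes c_2^*\cV_0$. Its partial trace over the dualizable object $c_2^*\cV_0$ is a class $t\in H^0(\Fix,\Psi')$, computed in $D_\ell$. The identity
\[D(\Psi\otimes\cV_0)\boxtimes(\Psi\otimes\cV_0)=(D\Psi\boxtimes\Psi)\otimes(\cV_0^\vee\boxtimes\cV_0)\]
is compatible with evaluation. Hence $\mathrm{Tr}_{\Psi\otimes\cV_0}(U_n)=\tau(t)$.

By absolute purity, the cone of $\one\to\Psi'$ is an iterated extension of objects $\one(-k)[-k]$, with $k\ge1$, supported on $k$-fold intersections of the components of $\sC_0$. By \eqref{eq:neg}, $t$ therefore comes from a class $t'\in H^0(\Fix,\one)$. The composite $\one\to\Psi'|_\Fix\to\omega_\Fix$ is the class of a zero-cycle $\sum_xb_x[x]$ with $b_x\in\Q$. We obtain
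\[\int_\Fix\tau(t)=\sum_xb_x\sum_{\bar x\mapsto x}t'(\bar x),\]
where $\bar x$ runs through the $\overline\F_p$-points above $x$.

\textbf{Step 4: the values of $t'$.}
By flatness, $\bar x$ lifts to a point $z\in\sC(\cO_K)$ with $K/\Q_p$ finite. This point is $n$-fixed. Over $\cO_K$ we have $\chi\one=\one\oplus\one(-1)[-1]$, and the realization of $z^*\cE_0$ lies in degree $0$. So $H^0R_\ell(\chi z^*\cE)=H^0R_\ell(z^*\cE_0)$. The naturality of $\alpha$ and Theorem \ref{thm:comp}(b) show that $v$ pulls back to $u_z$. Hence $t'(\bar x)=t_z(u)$. The theorem follows from \eqref{eq:step1}, with coefficients $b_x/(1-p^n)$.
\end{proof}

\section{Proof of the Kottwitz formula for every $\lambda$}

\subsection{The boundary of Hodge type Shimura varieties}\label{ss:Hodge}

In this subsection and the next, $(G,X)$ is of Hodge type, with an embedding $G\subset\mathrm{GSp}(V)$ and a self-dual lattice in $V$. We assume that $\bK=\bK_p\bK^p$ lies in the principal congruence subgroup of some level $N\ge3$ prime to $p$. Let $\sS$ be the normalization in $\Sh_{\bK,E_\wp}$ of the Siegel moduli scheme of level $N$ over $\cO_{E_\wp}$. Let $\cA\to\sS$ be the universal abelian scheme. If $\bK_p$ is hyperspecial, then after shrinking $\bK^p$ the embedding and lattice can be chosen so that $\sS$ is smooth \cite{Ki1,KMP}.

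\begin{prop}\label{prop:clean}
For every $k\geq1$ and every finite extension $K/E_\wp$, the abelian scheme $\cA^k$ over the $\Z_p$-scheme $\sS\otimes\cO_K$ is clean.
\end{prop}

\begin{proof}
For a suitable smooth projective toroidal compactification $\bar{\mathcal M}$ of the Siegel scheme, the $k$-th power of the universal abelian scheme extends to a projective log smooth morphism $\bar{\mathcal N}\to\bar{\mathcal M}$ \cite[VI.1]{FC}, \cite[Theorem 2.15]{La}. By \cite[Theorems 1 and 4.1.5]{MP}, which allow any level at $p$, $\sS$ has a toroidal compactification $\bar\sS\to\bar{\mathcal M}$. After a projective refinement of the cones, $\sS\subset\bar\sS$ is \'etale locally $B\times\Gm^a\subset B\times\A^a$ with $B$ normal. A function on such a chart that is invertible off the boundary is locally a unit times a monomial. So $\bar\sS\to\bar{\mathcal M}$ is a morphism of log schemes.

Let $\bar Y$ be the fine and saturated pullback of $\bar{\mathcal N}$ to $\bar\sS\otimes\cO_K$. It is proper, and $J:\cA^k\to\bar Y$ is the locus where its log structure is trivial. By Kato's criterion \cite[Theorem 3.5]{Ka}, $\bar Y$ is \'etale locally smooth over the product of $B_{\cO_K}$ with a toric scheme, and $\cA^k$ is the preimage of the torus.

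It suffices to show that $J_!\chi\one\to\chi J_!\one$ is an isomorphism. Smooth base change, and proper pushforward along a toric resolution, reduce this to $B_{\cO_K}\times\Gm^a\subset B_{\cO_K}\times\A^a$. There $J_!\one$ is resolved by the unit objects of the coordinate subspaces. These are smooth over $B_{\cO_K}$, so on each of them $\chi\one$ is pulled back from $B_{\cO_K}$. The claim follows.
\end{proof}

\subsection{Traces of quasi-isogenies}

Choose tensors $s_\alpha$ on $V$ whose stabilizer is $G$. For $x\in\sS(\overline\F_p)$ they give tensors on the $\ell$-adic cohomology of $\cA_x$ for $\ell\ne p$. The comparison isomorphism for a lift of $x$ gives $\varphi$-invariant tensors on the isocrystal $D=H^1_\cris(\cA_x)[1/p]$. These do not depend on the lift \cite[Proposition 1.3.7]{KMS}. The Frobenius isogeny $\cA_x\to\cA_{\Fr^nx}$ respects all these tensors. Through a lift of $x$, the center $Z$ of $G$ acts on $\cA_x$ by quasi-isogenies.

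We use the following form of Rapoport--Zink uniformization.

\begin{thm}[{\cite[Theorem 1.3.3]{PR}, \cite{GLX}, \cite[Theorem 4.4.1]{DvHKZ}}]\label{thm:RZ}
Let $y$ be a point of a Shimura variety of Hodge type over a finite extension $K$ of $\breve\Q_p$, and suppose that its abelian variety has good reduction $A_0$. Let $\mathrm{Fil}$ be a weakly admissible filtration on $H^1_\cris(A_0)\otimes K$ that is geometrically conjugate to the Hodge filtration under the stabilizer of the crystalline tensors. After enlarging $K$, there are a point $y'$ with good reduction $A_0'$ and a quasi-isogeny $A_0'\to A_0$ that respects the \'etale and crystalline tensors and pulls $\mathrm{Fil}$ back to the Hodge filtration of $y'$.
\end{thm}

This is the effect of the uniformization map on classical points, since every weakly admissible classical point lies in the image of the period map. The statement is insensitive to the level and to replacing $V$ by a multiple, so the parahoric setting of the references is no restriction.

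Let $\epsilon\in(\End\cA_x\otimes\Qb)^\times$ fix all the tensors, and let $\rho$ be a representation of $G_{\Qb}$. Each realization defines a $G$-torsor. So $\epsilon$ has a trace $\tr\rho(\epsilon)$ in $\Q_\ell\otimes_\Q\Qb$ for each $\ell\neq p$, and one in $\breve\Q_p\otimes_\Q\Qb$.

\begin{prop}\label{prop:conj}
Suppose that the Galois conjugates of $\epsilon$ lie in $Z(\Qb)\epsilon$. Then all these traces are equal to a single element of $\Qb$.
\end{prop}

\begin{proof}
We may replace $\epsilon$ by its semisimple part. The algebraic group $H$ generated by $Z$ and $\epsilon$ is defined over $\Q$. Over $\Q_p$ it embeds in the connected reductive group $J$ of automorphisms of $D$ that fix the tensors. It is generated by a central subgroup and one semisimple element, so it lies in a maximal torus of $J_{\Qb_p}$. Hence $H_{\Q_p}$ lies in any maximal $\Q_p$-torus $T$ of its connected centralizer in $J$. Over $\breve\Q_p$ we regard $T$ as a maximal torus of $G$. The slope cocharacter $\nu$ of $D$ is a Galois-invariant element of $X_*(T)_\Q$.

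Let $W$ be the absolute Weyl group of $(G,T)$. Let $\mathcal O\subset X_*(T)$ be the $W$-orbit of cocharacters that have the type of the Hodge filtration. For $\sigma\in\Gal(\Qb_p/\Q_p)$, let $\mu_\sigma$ be the dominant member of $\sigma\mathcal O$, and let $\bar\mu$ be the average of the $\mu_\sigma$. Mazur's inequality \cite[\S1.3]{KMS} says that $\nu$ lies in the convex hull of $W\bar\mu$. So
\[\nu=\sum_{v\in W}a_v\,v\bar\mu,\qquad a_v\in\Q_{\ge0},\quad\sum_v a_v=1.\]

Choose a totally real field $F$ such that $F_p=F\otimes\Q_p$ is a Galois field extension of $\Q_p$, with group $\Gamma$. We require that $F_p$ contain the splitting field $F'$ of $T$ and that all $[F_p:F']a_v$ be integers. We can then choose $v_\sigma\in W$, for $\sigma\in\Gamma$, so that on each coset of $\Gal(F_p/F')$ the value $v$ occurs with frequency $a_v$.

Let $T'=\Res_{F_p/\Q_p}T$. Its cocharacters are the functions $\mu':\Gamma\to X_*(T)$, with $(\sigma\mu')(\tau)=\sigma\mu'(\sigma^{-1}\tau)$. Define
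\[\mu'(\sigma^{-1})=\sigma^{-1}(v_\sigma\mu_\sigma)\in\mathcal O.\]
The Galois average of $\mu'$ takes the value $|\Gamma|^{-1}\sum_\sigma v_\sigma\mu_\sigma=\nu$ at $1$. By invariance it is the constant function $\nu$, which is the slope cocharacter of $D'=D\otimes_\Q F$.

The filtration of $D'$ defined by $\mu'$ is weakly admissible. Indeed, its Harder--Narasimhan filtration is $T'$-stable. In a $T'$-stable subisocrystal, Galois-conjugate characters of $T'$ have equal multiplicities. The Hodge and Newton numbers of such a subisocrystal therefore agree. This applies to $D'$ and to every step of its Harder--Narasimhan filtration, which is thus trivial.

Let $G'$ be the identity component of the subgroup of $\Res_{F/\Q}G_F$ with similitude in $\Gm$. It acts on $V\otimes F$ and carries a Shimura datum of Hodge type containing $(G,X)$. A lift of $x$ gives a point for $G'$ with reduction $\cA_x\otimes F$, up to isogeny. Since all values of $\mu'$ lie in $\mathcal O$, Theorem \ref{thm:RZ} applies to our filtration and yields a point $y'$.

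The group $H$ commutes with $\mu'$, so the $\Q$-algebra it spans preserves the filtration. This algebra therefore acts, up to isogeny, on the abelian variety of $y'$ \cite[Theorem 3.15]{BO}. The lifted $\epsilon$ fixes the $\ell$-adic tensors, and hence the Betti tensors for an embedding of $K$ in $\C$. It thus defines an element $\gamma'\in G'(\Qb)$. An embedding $F\to\Qb$ gives a retraction $G'_{\Qb}\to G_{\Qb}$, which extends $\rho$ to a representation $\rho'$ of $G'_{\Qb}$. By the Betti--\'etale and crystalline comparison isomorphisms for $y'$, every trace $\tr\rho(\epsilon)$ equals $\tr\rho'(\gamma')$.
\end{proof}

\subsection{From abelian type to Hodge type}

Return to $(G,X)$ of abelian type, and let $\xi$ be irreducible over $\Qb$. Write $\sF_{\xi,\iota}$ for the sheaf attached to $\iota:\Qb\to\Qb_\ell$. Choose an imaginary quadratic field $E_0$ in which $p$ splits, and put $E'=EE_0$. Our embedding into $\Qb_p$ takes $E'$ into $E_\wp$.

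\begin{lem}\label{lem:red}
There exist a datum $(G_1,X_1)$ of Hodge type with reflex field in $E'$, a level $\bK_1$ as in \S\ref{ss:Hodge}, a direct summand $\xi_1$ of some $(V^\vee_{\Qb})^{\otimes e}$, an algebraic Hecke character $\Omega$ of $E'$, and morphisms over $E'$
\[\Sh_\bK(G,X)\xleftarrow{\ \varpi\ }Y\xrightarrow{\ \varpi_1\ }\Sh_{\bK_1}(G_1,X_1)\]
with the following properties.

(i) $\varpi$ is finite \'etale and surjective, and $\varpi_1$ maps each geometric component isomorphically onto a geometric component.

(ii) $\varpi^*\sF_{\xi,\iota}\cong\varpi_1^*\sF_{\xi_1,\iota}\otimes\Omega_\iota$, where $\Omega_\iota$ is the Galois character attached to $\Omega$.

(iii) Let $(c_1,c_2):C\to Y\times Y$ be the pullback of a Hecke correspondence. Let $u_\iota:c_1^*\sF_{\xi_1,\iota}\to c_2^*\sF_{\xi_1,\iota}$ be the isomorphism obtained from (ii) by cancelling $\Omega_\iota$. For each $z\in C(\C)$ there are $\kappa\in\Qb$ and an invertible $\gamma\in\Hom(\cA_{c_1z},\cA_{c_2z})\otimes\Qb$ such that $u_{\iota,z}=\iota(\kappa\,\xi_1(\gamma))$ for all $\iota$. The element $\gamma$ respects the tensors, and its Galois conjugates lie in $Z_{G_1}(\Qb)\gamma$.

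(iv) If $\bK_p$ is hyperspecial, we can arrange that $\bK_{1,p}$ is hyperspecial, that the model of \S\ref{ss:Hodge} is smooth, and that $\Omega$ and $\pi_0(Y_{\Qb})$ are unramified above $p$.
\end{lem}

\begin{proof}
Apply \cite[2.3.10]{De} to each simple factor $\Res_{F/\Q}G^s$ of $G^\ad$, using the CM field $FE_0$ and a partial CM type induced from $E_0$. Take the identity component of the fiber product of the resulting groups over their similitude characters. (If $G$ is a torus, take $\Res_{E_0/\Q}\Gm$.) This gives $(G_1,X_1)$ of Hodge type with reflex field in $E'$, and a central isogeny $G_1^\der\to G^\der$ identifying the adjoint data. After conjugating by $G^\ad(\Q)$, we may assume that $X$ and $X_1$ share a component $X^+$.

Let $G_2=(G\times_{G^\ad}G_1)^\circ$, with projections $\phi$ and $\phi_1$. The component $X^+$ defines a Shimura datum for $G_2$, with reflex field in $E'$. The map $\phi_1$ identifies $G_2^\der$ with $G_1^\der$. By Schur's lemma,
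\[\xi\circ\phi=(\xi_1\circ\phi_1)\otimes\eta\]
for a representation $\xi_1$ of $G_1$ and a character $\eta$ of $G_2^\ab$. Twisting by the similitude, we may assume that $\xi_1$ is a summand of $(V_{\Qb}^\vee)^{\otimes e}$.

The hypothesis on $\xi$ makes $\eta$ trivial on an arithmetic subgroup of $G_2^\ab(\Q)$. By Chevalley's theorem, $\eta$ is trivial on $G_2^\ab(\Q)\cap\mathbf U$ for a compact open $\mathbf U=\mathbf U_p\mathbf U^p$ with $\mathbf U_p$ maximal. Extend $\eta$ from $G_2^\ab(\Q)$ to a character $\omega:G_2^\ab(\A_f)/\mathbf U\to\Qb^\times$. This is a nowhere vanishing section of the Betti local system attached to $\eta$. By the reciprocity law for tori, $\Gal(\Qb/E')$ acts on it through the characters $\Omega_\iota$ of an algebraic Hecke character $\Omega$ that is unramified above $p$.

Choose finitely many $b_k\in G(\A_f)$ such that the sets $X^+\times\{b_k\}$ cover $\Sh_\bK$, and a small compact open $\bK'\subset\bigcap_k b_k\bK b_k^{-1}$. Choose $\bK_1$ so that $\bK_1\cap G_1^\der(\A_f)$ maps into $\bK'$. Let $\bK_2\subset G_2(\A_f)$ be the intersection of the preimages of $\bK'$, $\bK_1$ and $\mathbf U$. Put $Y=\coprod_k\Sh_{\bK_2}(G_2)$. On the $k$-th copy, let $\varpi$ be $\phi$ followed by translation by $b_k$, and let $\varpi_1$ be $\phi_1$.

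The group $G_1^\ab(\Q)$ is discrete in $G_1^\ab(\A_f)$ and $\bK_1$ is neat. So the arithmetic groups defining the components of $\Sh_{\bK_1}$ lie in $G_1^\der(\Q)$. Since $\bK_2$ and $\bK_1$ have the same intersection with $G_1^\der(\A_f)$, we get (i). The section $\omega$ gives (ii).

For (iii), represent $c_iz$ by $(h_i,g_i)$ with $g_i\in G_2(\A_f)$. There is $\delta\in G(\Q)$ carrying $\phi h_1$ to $\phi h_2$ such that the Hecke isomorphism on Betti fibers is $\xi(\delta)$. Lift $\delta$ to $\tilde\delta\in G_2(\Qb)$, and put
\[\gamma=\phi_1(\tilde\delta),\qquad\kappa=\eta(\tilde\delta)\,\omega(g_1)\,\omega(g_2)^{-1}.\]
Then $u_{\iota,z}=\iota(\kappa\,\xi_1(\gamma))$. The image of $\gamma$ in $G^\ad$ is rational, which gives the assertion on conjugates. It also shows that
\[\{a\in\End V: ag=\mathrm{Int}(\delta)(g)\,a\text{ for all }g\in G_1\}\]
is a $\Q$-subspace whose $\Qb$-span contains $\gamma$. We have $\mathrm{Int}(\delta)\phi_1h_1=\phi_1h_2$, since the two sides agree in $G_1^\ad$ and in $G_1^\ab$. So this subspace consists of morphisms of Hodge structures, which proves (iii).

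For (iv), the group $G_1$ can be taken unramified at $p$ \cite[Lemma 4.6.6]{Ki2}. The $b_k$ can be taken in $G(\A_f^p)$ \cite[\S2.2]{Ki1}. Take $\bK'_p=\bK_p$, and let $\bK_{1,p}$ be hyperspecial at the same point of the reduced building. Then $\bK_{2,p}$ is hyperspecial, so $\pi_0(Y_{\Qb})$ is unramified above $p$ by the reciprocity law \cite[\S2.2]{Ki1}.
\end{proof}

We recall that $\WD(\Omega_\iota)$ at a place above $p$ is $\iota$ applied to the local component of $\Omega$, for every $\ell$. For $\ell=p$, the character $\Omega_\iota$ is potentially crystalline, and is crystalline where $\Omega$ is unramified \cite[Appendix B]{Co}.

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{thm:B}]
It suffices to find, for $\xi$ irreducible over $\Qb$, an element of $\Qb$ whose image under every $\iota$ is the Lefschetz number. Indeed, if $\xi$ is defined over $L$, the Lefschetz number depends only on $\iota|_L$, so the resulting element lies in $L$. We may assume that $f$ is a single double coset.

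\textbf{Step 1: passage to $Y$.}
Apply Lemma \ref{lem:red} and extend scalars to $E_\wp$. The operator $\varpi^*\circ f\circ(\deg\varpi)^{-1}\varpi_*$ has the same traces against $w$ as $f$. It is given by the correspondence in (iii), with $u_\iota$ multiplied by a locally constant function with rational values. We absorb this function into $u_\iota$ and $\kappa$. The factor contributed by $\Omega_\iota$ is independent of $\iota$. It remains to treat
\[\sum_i(-1)^i\tr\bigl(wT_{u_\iota}\mid\WD(H^i)\bigr),\qquad H^i=H^i_c(Y_{\Qb_p},\varpi_1^*\sF_{\xi_1,\iota}).\]

\textbf{Step 2: restriction of scalars to $\Q_p$.}
Fix two embeddings $\iota$; it is enough to compare these. Let $K/E_\wp$ be a finite Galois extension, with residue field $k$. Choose it so that the geometric components of $Y$ are defined over $K$ and the $H^i$ are semistable over $K$ for both embeddings. Regard $Y_K$ as a $\Q_p$-scheme. Its geometric cohomology is $\Ind_K^{\Q_p}H^i$.

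Identify $\WD(\Ind H^i)$ with the left $W_K$-equivariant functions $h:W_{\Q_p}\to\WD(H^i)$. Put $(\theta^*h)(x)=w\,h(w^{-1}x)$. This operator is induced by an automorphism $\theta$ of $Y_K$ coming from $\Gal(K/E_\wp)$. The space $\Dst(\Ind H^i)$ consists of the functions that factor through $n:W_{\Q_p}\to\Z$. The operator $\theta^*\Phi^{n(w)}$ acts on their values by $w$. So the sum in Step 1 is $[k:\F_p]^{-1}A_{n(w)}(\iota)$, where
\[A_n(\iota)=\sum_i(-1)^i\tr\bigl(T_{u_\iota}\theta^*\Phi^n\mid\Dst(\Ind H^i)\bigr),\qquad n\in\Z.\]

\textbf{Step 3: integral models.}
Let $\sS$ be the model of $\Sh_{\bK_1}$ from \S\ref{ss:Hodge}. By (i), $Y_K$ is open and closed in the generic fiber of a finite disjoint union $\sS'$ of copies of $\sS\otimes\cO_K$. The sheaf $\sF_{\xi_1,\iota}$ is a direct summand of the $e$-th relative cohomology of a power of $\cA$. This power is clean by Proposition \ref{prop:clean}. Extend $u_\iota$ by zero on a $G_1$-stable complement.

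The operator $T_{u_\iota}\theta^*$ is given by the correspondence $(\theta c_1,c_2)$ on $C_K$. Let $\sC$ be the normalization of $\sS'\times_{\Z_p}\sS'$ in $C_K$. Its two projections are proper. Indeed, by (iii) the two abelian varieties at a generic point of $C_K$ are geometrically isogenous. So for any discrete valuation of the function field, one has potentially good reduction if and only if the other does. Since $\sS'$ is finite over the Siegel scheme and $\sC$ is finite over $\sS'\times\sS'$, the valuative criterion applies.

\textbf{Step 4: the local terms.}
For large $n$, Theorem \ref{thm:fix} gives
\[A_n(\iota)=\sum_ja_j\,t_{z_j}(u_\iota),\]
with $a_j$ and $z_j$ independent of $\iota$. For $z=z_j$, choose an embedding $\Qb_p\to\C$ that makes $z$ a complex point over $E'$. Let $\kappa$ and $\gamma$ be as in (iii). Specialize $\gamma$ to characteristic $p$, and put $\epsilon=\gamma\circ\mathsf F^{-1}$. This is an automorphism of $\cA_{x_2}$ with coefficients in $\Qb$. It fixes all the tensors, and its Galois conjugates lie in $Z_{G_1}(\Qb)\epsilon$. By definition, $t_z(u_\iota)$ is the image under $\iota$ of $\kappa\tr\xi_1(\epsilon)$, computed in the $\ell$-adic or crystalline realization. By Proposition \ref{prop:conj}, there is $A_n\in\Qb$ with $A_n(\iota)=\iota(A_n)$, for all $n$ beyond some $n_0$.

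\textbf{Step 5: all $n$.}
Since $\Phi$ is invertible, $\sum_{n\ge n_0}A_n(\iota)X^n$ is a rational function whose expansion at infinity is $-\sum_{n<n_0}A_n(\iota)X^n$. Its expansion at $0$ shows that it is the image under $\iota$ of a rational function over $\Qb$ that is independent of $\iota$. The conclusion of Step 4 therefore holds for all $n\in\Z$, and in particular for $n(w)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
(1) We may assume that $\xi$ is irreducible over $\Qb$, and may make an unramified extension of $E_\wp$. By Lemma \ref{lem:red}, it suffices to treat $H=H^i_c(S_{\Qb_p},R^eg_*\Q_p)$, where $\sS$ is a smooth model of Hodge type over $\cO_{E_\wp}$ and $g$ is a power of its abelian scheme.

For a finite extension $K/E_\wp$, form $\cV$ and $M$ as in the proof of Theorem \ref{thm:fix} for $\pi:\sS\otimes\cO_K\to\Spec\Z_p$. The motive $\Log$ is a colimit of extensions of Tate motives, so cleanness persists after tensoring with it. Smooth base change and $\chi\Log=\one$ then show that the composite
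\[\pi_!\cV_0\to\chi M\to\chi(M\otimes\Log)\]
is an isomorphism. By Theorem \ref{thm:comp}, $D_{\cris,K}(H)=D_{\mathrm{st},K}(H)\cong H^iR_p(\pi_!\cV_0)$. The dimension of this space over $K_0$ is independent of $K$. For large $K$ it equals $\dim H$. Hence $H$ is crystalline.

(2) For a crystalline representation, a geometric Frobenius of $E_\wp$ acts on $\WD$ as $\varphi^r$. By (1) and Theorem \ref{thm:B}, the left side of \eqref{eq:K} is thus an element of $L$ independent of $\lambda$, for every $m$. For one $\lambda\nmid p$ and all large $m$, it equals the right side by \cite[Theorem 2]{KSZ}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:C}]
By the hypothesis on $f$, we may replace $H^i_c$ by its image $H^i_!$ in $H^i$. If $\xi$ has regular highest weight, $H^i_!$ vanishes outside the middle degree \cite{LiS}, and Theorem \ref{thm:B} applies directly.

Suppose that $\bK_p$ is hyperspecial, and take $\xi$ irreducible over $\Qb$. For the model in Lemma \ref{lem:red}(iv), the schemes $B$ in the proof of Proposition \ref{prop:clean} are smooth \cite[Theorem 2]{MP}. A toroidal resolution $\tilde Y$ of $\bar Y$ is then smooth and projective over $\cO_{E_\wp}$. After an unramified extension, $H^i_!$ is a subquotient of a sum of copies of $H^{i+e}(\tilde Y)\otimes\Omega_\iota$. So $\WD(H^i_!)$ is unramified. By the Weil conjectures and \cite{KM}, its Frobenius eigenvalues are images under $\iota$ of algebraic numbers of absolute value $cq^{i/2}$, where $c$ is independent of $i$ and $\iota$. Apply Theorem \ref{thm:B} to all powers of Frobenius, and separate the resulting exponential sums by absolute value.
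\end{proof}

\appendix
\section{A lemma on motivic sheaves}

The following lemma plays the role of Verdier's theorem on specialization to the normal cone, and the reduction by alterations follows \cite{Va}. The last paragraph of the proof is Springer's contraction argument.

Let $Y,Y'$ be $\F_p$-schemes with functions $t,t'$, and let $j:Y'[1/t']\to Y'$ be the inclusion. Put $P=\{st=t'\}\subset Y\times Y'\times\A^1$, and let $a:Y[1/t]\times Y'\to P$ be the open immersion.

\begin{alem}\label{lem:A}
For $F\in D_\ell(Y[1/t])$ and a constructible motive $M$ on $Y'[1/t']$, the object $\cG=a_*(F\boxtimes j_!M)$ vanishes on $\{s=0\}$.
\end{alem}

\begin{proof}
Consider proper maps $Y''\to Y'$ such that $Y''$ is smooth and the zero set of $t'$ in $Y''$ is a strict normal crossings divisor. By \cite{dJ} and \cite[\S4.4]{CD}, the Tate twists of the direct images of $\one$ under such maps generate the constructible motives on $Y'[1/t']$, under triangles and direct summands. By proper base change we may replace $Y'$ by $Y''$ and $M$ by $\one$. Working \'etale locally and absorbing a unit into $s$, we may assume that $Y'=\A^d$ and $t'=x_1^{e_1}\cdots x_d^{e_d}$.

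The locus $\{s=0\}$ is covered by the loci $\{s=x_i=0\}$ with $e_i>0$. So assume $e_1>0$, and put $P_0=\{s=x_1=0\}=Y\times\A^{d-1}$. Let $\rho:P\to P_0$ be the projection. Homotopy invariance shows that the direct image along $\A^1$ of $F'\boxtimes(\Gm\to\A^1)_!\one$ vanishes for every $F'$. Applying this to the coordinate $x_1$ gives $\rho_*\cG=0$.

Let $\cG'$ be the extension by zero of $\cG|_{P\setminus P_0}$. It remains to show that $\rho_*\cG'=0$, since then $\cG|_{P_0}=\rho_*\cG=0$. The monoid $\A^1$ acts on $P$ by $(x_1,s)\mapsto(\theta x_1,\theta^{e_1}s)$. Let $h:\A^1\times P\to P$ be the action and $\pr$ the projection. Smooth base change gives $h^*\cG'\cong\pr^*\cG'$ on $\Gm\times P$, while $h^*\cG'$ vanishes on $\{0\}\times P$. Hence $\pr_*h^*\cG'=0$. Restriction to $\theta=1$ shows that the identity of $\rho_*\cG'$ factors through $\rho_*h_*h^*\cG'$. Since $\rho h=\rho\,\pr$, this object is zero.
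\end{proof}

\end{document}
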